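\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\AAA}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\pp}{\mathbf{p}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\vol}{vol}

\title[The symplectic Graber-Harris-Starr theorem]{The symplectic Graber-Harris-Starr theorem with one insertion}
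\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Tian asked whether a rationally connected fibration over a curve has a section class with a non-zero Gromov-Witten invariant. He proved this for towers of rational curve and surface fibrations over $\PP^1$. We show that every rationally connected fibration, over a curve of any genus, has such an invariant with a single primary insertion. This number of insertions is optimal. The one-point invariants define an element of the small quantum cohomology of the fiber, which generalizes the Seidel element. We prove that for every K\"ahler class it is invertible in a field factor of this ring.
\end{abstract}

\maketitle

\section{Introduction}

We work over $\CC$. By a \emph{rationally connected fibration} we mean a morphism $\pi:X\to C$ from a smooth projective variety onto a smooth curve, with rationally connected general fiber. Such a morphism has a section \cite{GHS}. As in \cite{Tian}, a curve class is a \emph{section class} if it has intersection number $1$ with a fiber.

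\begin{ques}[Tian, \cite{Tian}]\label{ques}
Does every rationally connected fibration have a non-zero Gromov-Witten invariant in a section class?
\end{ques}

Tian gave a positive answer when $C=\PP^1$ and the generic fiber is a tower of rationally connected fibrations of relative dimension at most $2$. His invariants have many insertions, and their number depends on the fibration. Lehmann and Tanimoto \cite{LT} obtained finer results for del Pezzo fibrations. For smooth morphisms to $\PP^1$ the answer is positive by the work of Seidel and McDuff \cite{Seidel,McDuff}.

We remove the assumptions on the fiber and on the base, and we need only one insertion.

\begin{thm}\label{thm:one}
Let $\pi:X\to C$ be a rationally connected fibration over a curve of genus $g$, and let $\iota:F\to X$ be a smooth fiber. Then there are a section class $\beta$ and a class $\gamma\in H^*(F,\QQ)$ such that
\[
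\langle \iota_*\gamma\rangle^X_{g,\beta}\neq 0.
\]
If $g=0$, we may take $\gamma$ to be the class of a subvariety of $F$.
\end{thm}

\begin{rem}
The insertion cannot be dropped, since the section classes of $\PP^1\times\PP^1$ have odd virtual dimension. It cannot always be a point either, since those of $\mathbb{F}_1$ have even virtual dimension.
\end{rem}

One-point invariants belong to the \emph{small} quantum cohomology of the fiber. Let $\omega$ be a K\"ahler class on $X$. Let $QH(F,\omega)$ be the small quantum cohomology ring over the field of series $\sum a_iT^{\lambda_i}$, where $a_i\in\QQ$ and the real exponents tend to $+\infty$. Define $S(X,\omega)\in QH(F,\omega)$ by
\[
\int_F S(X,\omega)\cup\gamma=\sum_{\beta\cdot F=1}T^{\omega\cdot\beta}\langle\iota_*\gamma\rangle^X_{g,\beta}.
\]
For a smooth morphism to $\PP^1$ this is the Seidel element, which is a unit. The following substitute holds with arbitrary singular fibers and in any genus.

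\begin{thm}\label{thm:field}
For every rationally connected fibration and every K\"ahler class $\omega$, the ring $QH(F,\omega)$ has a direct factor which is a field and in which $S(X,\omega)$ is non-zero. In particular $S(X,\omega)$ is not nilpotent.
\end{thm}

\begin{rem}
\begin{enumerate}
\item For $X=F\times\PP^1$ we obtain a field factor in the small quantum cohomology of any smooth projective rationally connected variety, for any K\"ahler class. See \cite{Galkin} for toric Fano varieties.
\item We do not know whether the point class is non-zero in this factor. If it is, one can add any number of point insertions in Theorem \ref{thm:one}. We also do not claim that the invariants are enumerative.
\end{enumerate}
\end{rem}

The difficulty is that obstructed curves might cancel the contribution of free sections. Suppose that $C=\PP^1$ and that the one-point invariants vanish. In Section 2 we define reduced invariants, which discard rational tails that cannot be smoothed. We show that their generating series then vanish at \emph{positive} values of the parameters. In Section 3 we show that reduced invariants with a general base point are volumes of spaces of actual maps, and an asymptotic comparison of volumes gives a contradiction. Higher genus is reduced to genus zero by Weil restriction.

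Several ideas come from elsewhere. Graph spaces and their localization are due to Givental \cite{Givental}, and volumes of spaces of based maps appear in \cite{Braverman}. Trading tails for insertions is the mechanism of quasimap wall-crossing \cite{CK}, and passing to a main component goes back to \cite{VZ}. The closest results to Lemma \ref{lem:enum} are those of Starr \cite{Starr} and Wu \cite{Wu} on the positivity of point descendants, which restrict the curve class or the canonical class. The limit $z\to0$ is suggested by \cite{GGI}. The reduction to genus zero adapts \cite{Costello}.

\section{Comparison of Gromov-Witten invariants with reduced invariants}

Until Section \ref{sec:final} we assume $C=\PP^1$. Put $n=\dim X$, and fix a very ample divisor $H$ such that $T_X(H)$ is globally generated. A curve class is \emph{vertical} if it has degree $0$ over $C$.

We use rational Chow groups of derived Artin stacks \cite{Khan}. They are the usual ones for Deligne-Mumford stacks, and they do not change on passing to a vector bundle stack. A quasi-smooth morphism $f$ has a pull-back $f^!$, compatible with composition, base change and proper push-forward. If the target is smooth, the pull-back of its fundamental class is the class of the intrinsic normal cone in the normal bundle stack of $f$.

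We also use the following theorem \cite{HP}. If $Z\to B$ is proper and of finite Tor-amplitude, then $\Map_B(Z,X)$ is a derived Artin stack, locally of finite type. Its relative tangent complex at a map $s$ is $R\Gamma(Z,s^*T_X)$.

\subsection{Reduced invariants}

A \emph{rooted curve} is a prestable curve $\Gamma$ of genus $0$ with unordered marked points and a map $w:\Gamma\to\PP^1$ of degree $1$. The component that dominates $\PP^1$ is the \emph{root}. Every other component is labelled by an effective curve class of $X$, and has at least three special points if its class is zero. Classes add up when a node is smoothed, and are forgotten on merging with the root. Rooted curves form a smooth Artin stack $\fM$.

A \emph{tail} is a subcurve cut off from the root by one node. A \emph{cluster} is a fiber of $w$ which is a tail or a marked point. The \emph{type} $c=(\beta,m)$ of a tail or cluster consists of its class and its number of marked points. Its \emph{size} is $|c|=H\cdot\beta+m$. The tails $\Sigma$ and the marked points $p_i$ sweep out divisors on the universal curve, and we put
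\[
\Delta=\sum_\Sigma|\Sigma|\,\Sigma+\sum_i p_i.
\]
Then $\OO(-\Delta)$ has degree $H\cdot\beta$ on a component with label $\beta$. The morphism $\Delta\to\fM$ is proper and of finite Tor-amplitude, but not flat. Taking only maps which have the prescribed classes on the labelled components, we get quasi-smooth morphisms
\[
G=\Map_\fM(\Gamma,X)\xrightarrow{\ \rho\ }\cL=\Map_\fM(\Delta,X)\longrightarrow\fM.
\]
Here $G$ is the union of the usual graph spaces $G_\beta$, where $\beta$ is the total class.

A prime will indicate that one marked point is distinguished. Let $\Mb_c$ be the stack of genus $0$ stable maps of type $c$ with an additional attaching point, at which we evaluate. For $c=(0,1)$ put $\Mb_c=X$.

\begin{lem}\label{lem:smooth}
\begin{enumerate}
\item For $j\geq1$, the restriction morphism $\Map_\fM((j+1)\Delta,X)\to\Map_\fM(j\Delta,X)$ is smooth.
\item Forgetting the distinguished point gives a smooth morphism $\cL'\to\cL\times_\fM\Gamma$.
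\item Pull $\cL$ back to the stack of rooted curves with a chosen tail of type $c$. Replacing this tail by a marked point gives a smooth morphism to $\cL'\times_X\Mb_c$.
\item The locus in $\cL$ with a single cluster, of type $c$, is a gerbe over $\Mb_c\times_XJ$. Here $J\to X\times\PP^1$ is the bundle of $(|c|-1)$-jets of maps from $\PP^1$ to $X$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $Z$ be a closed subscheme of a rooted curve, supported on the clusters. Then $H^1(\OO_Z)=0$, so line bundles on $Z$ are determined by their degrees. Hence $s^*T_X(-j\Delta)\cong s^*(T_X(jH))$ is globally generated on $Z$, and all its quotients have $H^1=0$.

The morphisms in (1)--(3) are given by restriction. In (2) we restrict to the pull-back of the divisor $\Delta$ of the curve with the point forgotten. In (3) we restrict to the union of the tail and the divisor $\Delta$ of the remaining curve. In each case the relative tangent complex is $R\Gamma(s^*T_X\otimes\mathcal{Q})$ for a complex $\mathcal{Q}$ in degrees $\leq0$. The sheaf $\mathcal{H}^0(\mathcal{Q})$ is a quotient of $\OO(-j\Delta)$, where in (2) and (3) we take $j=1$ and the smaller $\Delta$. So there is no cohomology in positive degrees.

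For (4), let the cluster be a tail $\Sigma$ with node $q$. The classical truncation of the fiber of $\Delta$ is the union of $\Sigma$ and a subscheme of length $|c|$ of the root. The only other cohomology sheaf of $\OO_\Delta$ is $\OO_\Sigma(-\Delta-q)$, in degree $-1$. We have $H^1(\Sigma,s^*T_X(-\Delta-q))=0$. Thus restriction to the truncation is smooth, and a map on the truncation extends uniquely up to isomorphism.
\end{proof}

Order the marked points for a moment. The locus in $\cL$ with $m$ marked points and no tails is then an open subset of $(X\times\PP^1)^m$.

\begin{defn}
For a list $\bW=(W_1,\dots,W_m)$ of subvarieties of $X\times\PP^1$, intersect $\prod W_i$ with this open set, and let $\cL(\bW)$ be the closure in $\cL$. The \emph{reduced class} with constraints $\bW$ is $\rho^![\cL(\bW)]$.
\end{defn}

Let $\beta$ be a section class. On the open part of $G_\beta$ where all tails are vertical, $\pi\circ s$ defines a morphism to $\mathrm{PGL}_2$. Its derived fiber $M_\beta$ over the identity is the usual space of stable maps to $X$, and the open part is $M_\beta\times\mathrm{PGL}_2$. The morphism $M_\beta\to\cL$ is quasi-smooth, so $M_\beta$ also carries reduced classes.

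Choose subvarieties $A_1,\dots,A_r\subsetneq X$ whose classes span the algebraic cohomology of positive degree, and such that
\begin{equation}\label{eq:positive}
H+H^2+\dots+H^n=\sum_i\alpha_i[A_i],\qquad\alpha_i\in\QQ_{>0}.
\end{equation}
This is possible because every subvariety is a component of a complete intersection. For $\mm=(m_1,\dots,m_r)$, let $\bA^\mm$ be the list containing $m_i$ copies of $A_i\times\PP^1$. For a subvariety $V\subset F$ put
\[
\Psi_V(T,t)=\sum_{\beta\cdot F=1}\sum_\mm T^{H\cdot\beta}\frac{t^\mm}{\mm!}\int_{M_\beta}\rho^![\cL(V\times\PP^1,\bA^\mm)].
\]
The rest of this section proves the following comparison.

\begin{prop}\label{prop:compare}
Assume that
\begin{equation}\label{eq:vanish}
\sum_{\beta\cdot F=1}T^{H\cdot\beta}\langle[V]\rangle^X_{0,\beta}=0\quad\text{for all subvarieties }V\subset F.
\end{equation}
Then there are series $t_i(\epsilon)=\alpha_i\epsilon+\cdots\in\QQ[[\epsilon]]$ such that $\Psi_V(\epsilon^2,t(\epsilon))=0$ for all $V\subset F$.
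\end{prop}

\subsection{Local cycles}

For the rest of this section all tails are vertical. Let $\cN\to\cL$ be the vector bundle stack
\[
N_{\cL/\fM}\oplus\bigoplus_i ev_i^*T_{X\times\PP^1}.
\]
A cycle $Z$ on $\cN$ defines a Chow class on $\cL$. We pull this class back to $M_\beta$, forget the marked points, multiply by $\epsilon^{2H\cdot\beta}$, and sum over section classes. Denote the result by $\{Z\}$, and the degree of its zero-dimensional part by $\langle Z\rangle$.

Let $\cN_c\subset\cN$ be the locus with a single cluster, of type $c=(\beta,m)$. For an integral closed substack $V\subset\cN_c$ and $a\geq0$, we give $\epsilon^a[V]$ the \emph{order} $a+2H\cdot\beta$. A \emph{local cycle} is a formal linear combination of such terms, with finitely many of each order. It \emph{lies over $F$} if all its clusters are mapped into $F$. Cycles on $X\times\PP^1$ give local cycles by pull-back to $\cN_{(0,1)}$.

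Rooted curves whose clusters lie over distinct points can be combined by fiber product over $\PP^1$. This gives an \'etale morphism $\mu$ from an open substack of $\cN^k$ to $\cN$. For local cycles $Y$ and $U$, with $Y$ of positive order, put
\[
e^Y=\sum_{k\geq0}\frac1{k!}\overline{\mu_*(Y^{\times k})},\qquad Ue^Y=\frac{d}{du}e^{Y+uU}\Big|_{u=0}.
\]
The term $k=0$ is the closure of the open point with no clusters. The cycles $Z=e^Y$ and $Z'=Ue^Y$ satisfy
\begin{equation}\label{eq:mult}
\mu^*Z=Z\times Z,\qquad\mu^*Z'=Z'\times Z+Z\times Z'.
\end{equation}
Conversely, all solutions of \eqref{eq:mult} in which $Z$ has coefficient $1$ at the open point are of this form. Indeed, a point with $k$ clusters comes from a product of $k$ loci $\cN_c$, and \'etale pull-back preserves multiplicities. So \eqref{eq:mult} determines all coefficients from those at points with one cluster.

For example, the normal cone of a product is the product of the normal cones. Hence the intrinsic normal cone of the unmarked part of $\cL\to\fM$ is $e^{Y_0}$ for a local cycle $Y_0$ of order at least $2$, and
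\begin{equation}\label{eq:vir}
\{e^{Y_0}\}=\sum_\beta\epsilon^{2H\cdot\beta}[M_\beta]^{\mathrm{virt}}.
\end{equation}

An \emph{operator of order $k$} is a series $R(Y)=\sum_{j\ge0}R_j(Y,\dots,Y)$ of multilinear maps on local cycles with two properties. First, the order of a value of $R_j$ is at least $k$ plus the sum of the orders of the arguments. Second, the value lies over $F$ if one of the arguments does. The \emph{leading term} of $R$ is the part of order $k$ of $R_0$. We call $R$ a \emph{relation} if $\langle R(Y)e^Y\rangle=0$ for all $Y$.

For $\gamma\in H^*(X)$, let $\kappa_\gamma$ be the class on $M_\beta$ obtained by integrating $\gamma$ along the universal curve. For a cycle $W$ on $X\times\PP^1$, let $\overline W\in H^*(X)$ be the restriction of its class to the graph of $\pi$.

\begin{lem}\label{lem:operators}
\begin{enumerate}
\item For each cycle $W$ on $X\times\PP^1$ there is an operator $R_W$ with leading term $W$ such that $\{R_W(Y)e^Y\}=\kappa_{\overline W}\cap\{e^Y\}$ in homology.
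\item Every homogeneous local cycle $U$ of order $k$ is the sum of $\epsilon^kW$, for a cycle $W$ on $X\times\PP^1$, and the leading term of a relation.
\end{enumerate}
If the given cycle lies over $F$, then so do the cycles and the values of the operators constructed from it.
\end{lem}

\begin{proof}
(1) We may assume that $W$ is integral. Let $Z$ be the flat pull-back of $e^Y$ under forgetting the distinguished point (Lemma \ref{lem:smooth}(2)), with the summand $ev^*T_{X\times\PP^1}$ at that point omitted. The normal cone of $Z\times_{X\times\PP^1}W$ in $Z\times W$, taken component by component, is a cycle on $\cN'$. It represents the intersection with $W$. Its push-forward under the finite \'etale map $\cN'\to\cN$ satisfies the second equation of \eqref{eq:mult}, so it has the form $R_W(Y)e^Y$.

Under specialization the total degree of the tails cannot drop. Moreover, a vertical cluster which meets $F$ is contained in $F$. Thus $R_W$ is an operator with the stated properties.

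(2) We construct two kinds of relations. First, let $\theta$ be a non-zero rational function on $V\subset\cN_c$. Its norms under $\mu$ are rational functions on the components of $Ve^Y$. The sum of their divisors is rationally equivalent to zero and satisfies the second equation of \eqref{eq:mult}. As in (1), this gives a relation with leading term $\operatorname{div}\theta$.

Second, let $V\subset\cN_c$ be the inverse image of a subvariety $Z\subset\Mb_c\times\PP^1$, where $c=(\beta,m)$ is the type of a tail. We claim that the constant operator $V-\epsilon^{2H\cdot\beta}ev_*Z$ is a relation. We may form $Ve^Y$ over the stack of curves with a chosen tail. Closure commutes with the smooth pull-back of Lemma \ref{lem:smooth}(3), and with the induced smooth pull-back of normal bundle stacks. So the class of $Ve^Y$ comes from the class of the closure of $Z\times e^Y$ on $\cL'\times_X\Mb_c$. The push-forward of the latter to $\cL'$ is the class of the closure of $ev_*Z\times e^Y$. Stable maps with a chosen tail form the derived fiber product $M'\times_X\Mb_c$. The claim follows because $\rho^!$ commutes with proper push-forward.

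By Lemma \ref{lem:smooth}(4), the map $\cN_c\to\Mb_c\times\PP^1$ is a composition of smooth morphisms whose fibers are gerbes over affine spaces. Here the automorphisms in that lemma act trivially on $H^1(\Delta,s^*T_X)$, since this group depends only on the classical truncation of $\Delta$. By Noetherian induction, as in \cite[Proposition 1.9]{Fulton}, every cycle on $\cN_c$ is a sum of principal divisors and a pull-back from $\Mb_c\times\PP^1$. The same argument applies over $F$. Now use the two kinds of relations.
\end{proof}

\subsection{Proof of Proposition \ref{prop:compare}}

Let $\mathcal{I}\subset H^*(X,\QQ)$ be spanned by the subvarieties of $F$. For an algebraic class $\tau$ put
\[
\Phi_\tau(a_1,\dots,a_k)=\sum_{\beta\cdot F=1}\sum_m\frac{T^{H\cdot\beta}}{m!}\langle a_1,\dots,a_k,\underbrace{\tau,\dots,\tau}_m\rangle^X_{0,\beta}.
\]

\emph{Step 1.} We find an algebraic class $\tau=\epsilon(H+\dots+H^n)+O(\epsilon^2)$ such that $\Phi_\tau(\gamma)=0$ for $T=\epsilon^2$ and all $\gamma\in\mathcal{I}$. This is a variant of reconstruction \cite{KM}.

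Let $\star$ be the big quantum product of $X$ at $\tau$, formed with vertical classes only. Multiplication by algebraic classes preserves $\mathcal{I}$, and $F\star a=F\cup a$. Let $\gamma\in\mathcal{I}$, so that $F\star\gamma=0$. The WDVV equations for $(\gamma,b,F,F)$ and $(a,b,\gamma,F)$, together with the divisor axiom, give
\begin{align*}
\Phi_\tau(b\star\gamma)&=\Phi_\tau(\gamma,bF),\\
\Phi_\tau(a\star b,\gamma)&=\Phi_\tau(b,a\star\gamma)+\Phi_\tau(a,\gamma,bF).
\end{align*}
Differentiating the first equation in the direction $a$ and substituting, we get
\begin{equation}\label{eq:leibniz}
\Phi_\tau(a\star b,\gamma)=\Phi_\tau(b,a\star\gamma)+\Phi_\tau(a,b\star\gamma)+\Phi_\tau(\partial_a(b\star\gamma)).
\end{equation}
Define a formal series $\tau(T,u)$ by
\[
\tau(T,0)=0,\qquad\partial_u\tau=\sum_{k=1}^nh^{\star k},\qquad h=H+T\partial_T\tau.
\]
Let $\phi$ be the linear form $\Phi_{\tau(T,u)}$ on $\mathcal{I}$. The divisor axiom gives $T\partial_T\phi(\gamma)=\Phi_\tau(h,\gamma)$. Repeated use of \eqref{eq:leibniz} now yields an equation $\partial_u\phi=B_1T\partial_T\phi+B_0\phi$, where $B_0$ and $B_1$ are matrices of power series. By \eqref{eq:vanish} we have $\phi=0$ at $u=0$, hence identically. Put $T=\epsilon^2$ and $u=\epsilon$.

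\emph{Step 2.} Call a local cycle $Y$ \emph{null} if $\langle Ue^Y\rangle=0$ for all $U$ lying over $F$. We construct a null cycle.

For an operator $R$ of positive order, the equation $dY/du=R(Y)$ can be solved order by order, with coefficients polynomial in $u$. Along a solution, the derivative of $e^Y$ is $R(Y)e^Y$. By \eqref{eq:positive} there is a series of cycles $W=\epsilon\sum\alpha_iA_i\times\PP^1+O(\epsilon^2)$ with $\overline W=\tau$. Follow the flow of $R_W$ from $Y_0$ to time $1$. We obtain a local cycle $Y$ which agrees with $W$ in order $1$, and by \eqref{eq:vir},
\[
\{e^Y\}=\exp(\kappa_\tau)\cap\sum_\beta\epsilon^{2H\cdot\beta}[M_\beta]^{\mathrm{virt}}.
\]
Apply Lemma \ref{lem:operators} order by order. It writes any $U$ over $F$ as a convergent sum of terms $R(Y)$, with $R$ a relation, and terms $\epsilon^kR_{W'}(Y)$, with $W'$ supported on $F\times\PP^1$. Since $\langle R_{W'}(Y)e^Y\rangle=\Phi_\tau(\overline{W'})=0$, the cycle $Y$ is null.

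\emph{Step 3.} The flow of a relation $R$ of positive order preserves null cycles. Indeed, differentiating the identity $\langle R(Y)e^Y\rangle=0$ in the direction $U$ shows that along the flow
\[
\frac{d}{du}\langle Ue^Y\rangle=-\langle(\partial_UR)(Y)\,e^Y\rangle.
\]
If $U$ lies over $F$, so does $(\partial_UR)(Y)$. We conclude by induction on the power of $u$.

The operator $R_{W'}$ is a relation whenever $\overline{W'}\in H^0(X)$, since then $\kappa_{\overline{W'}}=0$. So by Lemma \ref{lem:operators}, every local cycle of pure order $k$ is a combination of the $\epsilon^kA_i\times\PP^1$ minus the leading term of a relation. The time $1$ flow of this relation adds its leading term to $Y$ and otherwise changes only terms of order greater than $k$. Applying this for $k=2,3,\dots$, we reach in the limit a null cycle $Y=\sum t_i(\epsilon)A_i\times\PP^1$. For this cycle $\langle(V\times\PP^1)e^Y\rangle=\Psi_V(\epsilon^2,t(\epsilon))$. \qed

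\section{Proof of the main theorems}

\subsection{Localization}

Tails of all classes are allowed again, and marked points are ordered. Let $\CC^*$ scale $w$, with weight $z$ on the tangent line at $0$. We work in the ring $N^*(X)$ of cycles modulo numerical equivalence.

Fix a type $c=(\beta,m)$ and $m$ invariant constraints $\bW$. Let $i:\mathfrak{S}\to\fM$ be the locus with a single cluster, of type $c$ and at $w=0$. Its normal bundle $\nu$ records the position of the cluster and, for a tail, the smoothing of the attaching node. The inverse image of $\mathfrak{S}$ in $G_\beta$ is $\Mb_c$, because the root is contracted. Put
\[
I_{\beta,\bW}(z)=ev_*\frac{\rho^!i^![\cL(\bW)]}{e(\nu)}\in N^*(X)[z,z^{-1}],
\]
and $I_{0,\emptyset}=1$. For a subvariety $V\subset X$ define
\[
I_V=\sum_{\beta\cdot F=0}\sum_\mm T^{H\cdot\beta}\frac{t^\mm}{\mm!}I_{\beta,(V\times0,\bA^\mm)},\qquad
I_{\mathrm{sec}}=\sum_{\beta\cdot F=1}\sum_\mm T^{H\cdot\beta}\frac{t^\mm}{\mm!}I_{\beta,\bA^\mm}.
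\]
At $T=t=0$ we have $I_V=[V]$.

\begin{lem}\label{lem:poly}
Let $V'\subset X$ and $V\subset F$ be subvarieties. Then the series
\[
\int_XI_{V'}(z)I_V(-z)\qquad\text{and}\qquad z^2\int_XI_{\mathrm{sec}}(z)I_V(-z)
\]
contain no negative powers of $z$. The second one equals $\Psi_V$ at $z=0$.
\end{lem}

\begin{proof}
A fixed locus in $G$ has the form $\Mb_{c_0}\times_X\Mb_{c_\infty}$. It is the inverse image of the stratum of $\fM$ with clusters of these types at $0$ and $\infty$. By the self-intersection formula, its contribution to an integral is the Gysin restriction to this stratum divided by $e(\nu_0)e(\nu_\infty)$. The map $\mu$ pulls $\cL(\bW)$ back to the product of the corresponding cycles for the two clusters. The contracted root imposes the diagonal of $X$. So the contribution is $\int_XI_{\beta_0,\bW_0}(z)I_{\beta_\infty,\bW_\infty}(-z)$, where we exchange $0$ and $\infty$ in the second list.

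Thus the first series is the sum of the equivariant integrals of the reduced classes with constraints $V'\times0$, $V\times\infty$ and $\bA^\mm$, in vertical classes. These are polynomials in $z$, since $G_\beta$ is proper.

For the second series, take a section class and the constraints $V\times\infty$ and $\bA^\mm$. Restrict to the open set where the cluster at $\infty$ is vertical. Choose the coordinate on $C$ so that $\pi(F)=0$. Then
\[
\pi\circ s=\frac{u_1}{w-u_2},
\]
where $u_1=0$ means that the horizontal component is in a tail at $u_2$. This defines a proper morphism to $\AAA^2$, with weights $(1,1)$. The reduced class pushes forward to a polynomial in $z$ times $[\AAA^2]$. By localization, these polynomials are the coefficients of the second series.

The value at $z=0$ is the degree over a general point of $\AAA^2$. On $M_\beta\times\mathrm{PGL}_2$, the class with constraint $V\times\PP^1$ is $\mathrm{PGL}_2$-equivariant, so it is pulled back from $M_\beta$. Requiring the distinguished point to lie over $\infty$ cuts $\mathrm{PGL}_2$ down to the open set $u_1\neq0$ of $\AAA^2$. The degree is therefore the one occurring in $\Psi_V$.
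\end{proof}

\subsection{Curves through a general point}

Let $\bW$ be $\bA^\mm$ or $(V\times0,\bA^\mm)$, and let $c_i\geq1$ be the codimension of $W_i$ in $X\times\PP^1$. Put $D=H\cdot\beta$, and write $c_1(\beta)$ for $-K_X\cdot\beta$.

A point of $G_\beta$ determines a vector $\pp(w)$ of polynomials of degree at most $D$, up to a scalar \cite{Givental}. This vector describes the map on the root, with a tail of degree $k$ giving a common zero of order $k$. Suppose that there is no cluster at $\infty$ and that $\infty$ maps to a given point $x$. We normalize the leading coefficient of $\pp$. The other coefficients and the positions $w_i$ of the marked points then define a proper morphism to an affine space $\AAA$ with positive weights.

For an invariant subvariety $Z\subset\AAA$, write its equivariant integral as $\vol(Z)z^{-\dim Z}$. The number $\vol(Z)$ is positive, and cutting $Z$ by an equation of weight $k$ multiplies it by $k$. Let $Z_\beta(\bW)\subset\AAA$ be the closure of the locus of maps \emph{without tails} which satisfy the constraints.

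\begin{lem}\label{lem:enum}
For general $x$, the set $Z=Z_\beta(\bW)$ is empty or of pure dimension $v=c_1(\beta)-\sum(c_i-1)$, and
\[
\int_XI_{\beta,\bW}\cdot[pt]=\vol(Z)z^{-v}.
\]
\end{lem}

\begin{proof}
By localization, the left side is the integral of the push-forward of the reduced class to $\AAA$. Let $x$ vary. Take a component of $\rho^{-1}\cL(\bW)$ which has no cluster at $\infty$ and dominates $X$ by evaluation at $\infty$. We show that its image has dimension at most $v+n$, with strict inequality if there is a tail.

Let $K$ be the algebraic closure of its function field. Let $f:\PP^1_K\to X$ be the generic map on the root, and let $a_j\in K$ be the positions of the clusters. The dimension of the image is the rank of the map $\delta\mapsto(\delta f,(\delta a_j)_j)$ on $\operatorname{Der}_\CC K$.

The sections $\delta f$ generate a subsheaf $\cE\subset f^*T_X$, which has rank $n$ by dominance. Let $\ell_j$ be its colength at $a_j$. Put $\eta_j=1$ if some $\delta$ satisfies $\delta f=0$ and $\delta a_j\neq0$, and $\eta_j=0$ otherwise. Since $\cE$ is globally generated, $h^0(\cE)=n+\deg\cE$. So the dimension is at most
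\[
n+\deg f^*T_X-\sum_j(\ell_j-\eta_j).
\]
It suffices to prove that a cluster at $a$, of class $\beta'$, satisfies
\begin{equation}\label{eq:local}
\ell-\eta\geq\sum_{p_i\text{ in the cluster}}(c_i-1)-c_1(\beta'),
\end{equation}
with strict inequality for a tail.

Extend the given point of $\cL(\bW)$ to a $K[[u]]$-point whose generic fiber has no tails. By Lemma \ref{lem:smooth}(1), the map extends to every $j\Delta$, compatibly with the given map at $u=0$. By Grothendieck's existence theorem, it extends to the part of the family of curves over $B=K[[u,w-a]]$. In particular we get a map $s$ to $X$ from the punctured spectrum of $B$, which equals $f$ at $u=0$. The marked points are distinct divisors $w=w_i(u)$.

Extend each $\delta$ to $B$ by $\delta u=\delta w=0$. The sections of $s^*T_X$ form a reflexive, hence free, $B$-module $\Lambda_0$. Let $\Lambda\subset\Lambda_0$ be the reflexive hull of the span of $\partial_us$ and all the $\delta s$. It is also free of rank $n$. Let $\lambda$ be the colength of the completed stalk $\cE_a$ in $\Lambda/u\Lambda$.

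The divisor of a generator of $\det\Lambda_0$ is supported on the tail and has intersection number zero with the fiber $u=0$. So on the root this generator has order $-c_1(\beta')$. Along $w=w_i(u)$, let $W_i'\subset W_i$ be the closure of the image. There the generators of $\Lambda$ lie in
\begin{equation}\label{eq:tangent}
T_X\cap\big(T_{W_i'}+\langle(\partial_ws,1)\rangle\big),
\end{equation}
which has codimension at least $c_i-1$ in $T_X$. Hence $\det\Lambda$ is divisible by $\prod(w-w_i)^{c_i-1}$ in $\det\Lambda_0$, and
\[
\ell\geq\lambda+\sum(c_i-1)-c_1(\beta').
\]
If the cluster is a marked point then $\eta=0$, since the graph of $f$ meets $W_i$ in finitely many points. It remains to prove $\lambda>\eta$ for a tail.

We claim that a derivation $\xi=b\,\partial_u+\sum b_k\delta_k$, with coefficients in $B$ and $\xi s=0$, preserves the maximal ideal of $B$. Recall that in characteristic zero a derivation which preserves an ideal preserves its minimal primes. If $\beta'\neq0$, then $\xi$ preserves the base ideal of $s$, which is primary to the maximal ideal. If $\beta'=0$, the tail contains two marked points. Then $\xi$ preserves the inverse images of their constraints, hence both divisors $w=w_i(u)$, and hence their intersection. This proves the claim. Explicitly,
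\begin{equation}\label{eq:derivation}
b(0)=0,\qquad\sum b_k(0)\,\delta_ka=0.
\end{equation}

If $\lambda=0$, the $\delta s$ generate $\Lambda$ by Nakayama's lemma. Expressing $\partial_us$ in terms of them contradicts \eqref{eq:derivation}.

Suppose $\lambda=\eta=1$. Choose $\delta_0$ with $\delta_0f=0$ and $\delta_0a\neq0$, and choose a basis $\delta_1f,\dots,\delta_nf$ of $\cE_a$. The quotient $\Lambda/\sum_{k\geq1}B\delta_ks$ is a cyclic $K[[u]]$-module. In it, one of $\delta_0s$ and $\partial_us$ is a multiple of the other. By \eqref{eq:derivation} we must have
\[
\delta_0s=b(u)\,\partial_us+\sum_{k\geq1}b_k\delta_ks,\qquad b(0)=0.
\]
Setting $u=0$ gives $b_k(0)=0$ for all $k\geq1$. Then \eqref{eq:derivation} gives $\delta_0a=0$, a contradiction. This proves \eqref{eq:local}.

Finally, a dominant component without tails has dimension at least $v+n$, so equality holds at every step. Taking the constant $K[[u]]$-point, we see that $W_i'=W_i$ and that the graph of $f$ is not tangent to $W_i$. We also see that $\cE$ is exactly the subsheaf defined by the conditions \eqref{eq:tangent}. The tangent space of the component is then $H^0(\cE)$, of dimension $v+n$. So the component occurs with multiplicity one.
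\end{proof}

By \cite{GHS} and the smoothing of combs \cite[II.7]{Kollar}, there is a section on which $T_X$ is globally generated. Let $\sigma$ be its class, and put $e=H\cdot\sigma$.

\begin{lem}\label{lem:lower}
Fix $V\subset X$, and put $k=c_1(\sigma)+\operatorname{codim}V-2$. For vertical classes $\beta$ we have, uniformly in $\beta$ and $\mm$,
\[
\vol Z_\beta(V\times0,\bA^\mm)\leq O\big((D+1)^k\big)\,\vol Z_{\beta+\sigma}(\bA^\mm).
\]
\end{lem}

\begin{proof}
Let $Z'$ be the variety on the left and $Z$ the one on the right. Their dimensions differ by $k+2$. On $Z$ write $\pi\circ s=\pi(x)+u_1/(w-u_2)$, and add $u_1,u_2$ to the coordinates. This is a finite birational modification, so it does not change the volume.

Let $f$ be a general point of a component of $Z_\beta(\bA^\mm)$. The sheaf $\cE$ of the previous proof is globally generated and equals $f^*T_X$ at $0$. So $f(0)$ is a general point of $X$, and we can attach there a free section of class $\sigma$. Extend $\cE$ by $T_X$ over the new component. Then $H^1(\cE(-\infty))=0$, so the node can be smoothed while keeping the constraints and the value at $\infty$. Thus the map $\pp\mapsto w^e\pp$ embeds $Z_\beta(\bA^\mm)$, and hence $Z'$, in $Z\cap\{u_1=u_2=0\}$.

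The function $u_1$ vanishes on no component of $Z$. Translation of $w$ preserves $Z\cap\{u_1=0\}$ and moves $u_2$. Hence the two equations, both of weight $1$, cut out an effective cycle of codimension $2$ with volume $\vol(Z)$.

On this cycle, require that $\pp$ be divisible by $w^e$ and that its coefficient of $w^e$ lie in the cone over $V$. These are equations of weight $O(D+1)$. Near a general point of $Z'$ their solutions are maps without base points, multiplied by $w^e$, which satisfy all the constraints. So the components of $Z'$ are components of the solution set, of codimension $k$. Cut $k$ times, using on each component an equation which does not vanish on it. This gives the inequality.
\end{proof}

\subsection{An estimate}

Put $N=1+D+|\mm|$. We call a series \emph{tame} if its coefficient of $T^Dt^\mm z^j$ vanishes unless $|j|=O(N)$, and has norm at most $e^{O(N)}N^j$. Products of tame series are tame, since $(N/N')^{N'}\leq e^N$. Suppose a tame matrix has no negative powers of $z$ and is a constant invertible matrix at $T=t=0$. Then its inverse is tame, by the geometric series.

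\begin{lem}\label{lem:tame}
The series $I_V$ and $I_{\mathrm{sec}}$ are tame.
\end{lem}

\begin{proof}
The number of effective classes of degree $D$ is polynomially bounded, so we may fix the type $c$. Let $J_0$ be the space of $(|c|-1)$-jets at $0$ of maps to $X$. Let $\hat J$ be the same space for the punctured affine cone over $X$. By Lemma \ref{lem:smooth}(4), the normal cone of $\cL(\bW)$ along $\mathfrak{S}$ descends to an effective cycle $\mathfrak{C}$ on $\nu\times_XJ_0$, where $\nu$ is viewed over $\Mb_c$. We obtain $I_{\beta,\bW}$ from $\mathfrak{C}$ by Gysin restriction to the constant jets, followed by localized push-forward to $X$.

\emph{Step 1. Coordinates.} Let $a$ and $u$ be the position and the smoothing parameter of the cluster. Let $q_i(w)$ be the monic polynomial whose zeros are the marked points with constraint $A_i$. Near $\mathfrak{S}$, the marked points and the zeros on the tail of a general linear form have positions $a+u\zeta$, with $\zeta$ bounded. Hence the coefficient of $w^{D-j}$ in $\pp$, and that of $w^{m_i-j}$ in $q_i$, vanish to order at least $j$ along $\mathfrak{S}$. We call those with $j>0$ the \emph{low coefficients}.

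Their leading forms define an equivariant morphism
\[
\nu\times_X\hat J\to\AAA^{\mathrm{low}}\times\hat J.
\]
(If there is a point with constraint $V\times0$, we include its position among the low coefficients.) These forms vanish together only on the zero section of $\nu$. Otherwise $u\neq0$ and all the $\zeta$ coincide, so that the first component of the tail is unstable. The morphism is therefore proper. Let $\mathfrak{D}$ be the push-forward of $\mathfrak{C}\times_{J_0}\hat J$, divided by $\mm!$. It is an effective cycle in an affine space of dimension $O(N)$.

\emph{Step 2. The degree of $\mathfrak{D}$ is at most $e^{O(N)}$.} The variety $X$ is rationally connected \cite{GHS}, so very free curves of bounded degree pass through all its points \cite[IV.3.9]{Kollar}. Let $\mathcal{S}$ be the space of maps $f:\PP^1\to X$ of degree $O(N)$ with $H^1(f^*T_X(-|c|))=0$. The jet map $\mathcal{S}\to J_0$ is smooth. Its image is open and $\CC^*$-invariant. It contains the constant jets, as we see by composing very free curves with $w\mapsto w^{|c|}$. Hence the jet map is surjective.

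The morphism $\rho$ is smooth at maps with a cluster of type $c$ at $0$ and root in $\mathcal{S}$. Near these maps, $\rho^{-1}\cL(\bW)$ is therefore the reduced closure of a locus of maps without tails. This locus has degree $\mm!$ over its image in the coordinates $(\pp,q_i)$. The image is open in the solution set of the following conditions, where $\varphi$ runs over equations of $X$, $V$ and $A_i$ respectively:
\[
\varphi(\pp)=0,\qquad\varphi(\pp(0))=0,\qquad q_i\mid\varphi(\pp).
\]
Take the quotients $\varphi(\pp)/q_i$ as additional unknowns. We then have equations of bounded degree in $O(N)$ variables. By B\'ezout's inequality \cite[Example 12.3.1]{Fulton}, the image has degree at most $e^{O(N)}$.

Rescale the low coefficients with the weights $j$ of Step 1, and pass to the flat limit. This does not increase the degree. The deformation to the normal cone along $\mathfrak{S}$ maps to this flat family, generically with degree $\mm!$. Comparing special fibers, we see that the pull-back of $\mathfrak{D}$ to the cone over $\mathcal{S}$ is bounded by the limit cycle.

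Finally, multiply the jet of the root by a unit of $\CC[w]/w^{|c|}$ with constant term $1$. This is a quadratic map in $O(N)$ variables, and it is a smooth surjection onto $\hat J$. Taking images under it multiplies degrees by at most $e^{O(N)}$. This proves the bound.

\emph{Step 3.} After dividing by scalars, $\mathfrak{D}$ is an invariant cycle in a sum of $O(N)$ line bundles over $X$. Each of them is $\OO$ or $\OO(H)$, with a weight $k_i$ such that $0<|k_i|\leq N$. Each weight occurs a bounded number of times, so $\prod_i(N/|k_i|)\leq e^{O(N)}$.

Degenerate $\mathfrak{D}$ by the fiberwise torus. The result is a sum of coordinate subbundles over subvarieties $Z_l\subset X$, with multiplicities $n_l$ such that $\sum n_l\deg Z_l\leq e^{O(N)}$. The norm of $[Z_l]$ in $N^*(X)$ is $O(\deg Z_l)$. Thus $I_{\beta,\bW}/\mm!$ is the sum of the classes $n_l[Z_l]$, each divided by the Euler class of its subbundle and multiplied by the Euler class of the normal bundle of the constant jets in $\hat J$. That normal bundle has $O(N)$ weights, all non-zero and at most $N$ in absolute value. Expanding in nilpotent classes costs only a polynomial factor in $N$. The required bound follows.
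\end{proof}

\subsection{Fibrations over the projective line}

\begin{prop}\label{prop:line}
Let $X\to\PP^1$ be a rationally connected fibration, and let $H$ be any ample class. Then \eqref{eq:vanish} does not hold.
\end{prop}

\begin{proof}
Suppose that it holds, and replace $H$ by a multiple as in Section 2. Choose subvarieties $V_b\subset F$, including a point, whose classes form a basis of the image of $\mathcal{I}$ in $N^*(X)$. Choose subvarieties $V_a'\subset X$, including $X$, such that the matrix $(V_a'\cdot V_b)$ is invertible. Put
\[
g_a=\int_XI_{V_a'}\cdot[pt],\qquad h=z^2\int_XI_{\mathrm{sec}}\cdot[pt].
\]
By Lemma \ref{lem:enum}, these series have non-negative coefficients.

A connected vertical curve which meets $F$ lies in $F$. So the $I_{V_b}$ take values in the span of the $[V_b]$, and $[pt]$ is a combination of the $I_{V_b}(-z)$ over $\QQ[z,z^{-1}][[T,t]]$. Pair this expression with the $I_{V'_a}(z)$ to solve for its coefficients, and then pair it with $I_{\mathrm{sec}}(z)$. We get
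\begin{equation}\label{eq:linear}
h=\sum_aQ_ag_a,\qquad Q_a=\sum_bP_b\,(P^{-1})_{ba},
\end{equation}
where $P=(P_{ab})$ and $P_b$ are the first and second series of Lemma \ref{lem:poly}. By Lemmas \ref{lem:poly} and \ref{lem:tame}, the $Q_a$ are tame and have no negative powers of $z$, and the $\Psi_{V_b}$ converge near the origin.

Artin's theorem \cite{Artin} says that a formal solution of real analytic equations agrees with a convergent solution to any given order. By Proposition \ref{prop:compare}, the $\Psi_{V_b}$ therefore have common zeros $(T,t)$ arbitrarily close to the origin, with all coordinates real and positive. Fix such a point. There all the $Q_a$ vanish at $z=0$.

Put $z=1/L$ for a large integer $L$. Let a subscript $d$ denote the terms of total degree $d$ in $(T,t)$. If the point was chosen small enough, tameness gives, with constants independent of $L$,
\begin{align*}
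|Q_{a,d}(z)|&=O(4^{-d}),\quad|Q_{a,d}(z)-Q_{a,d}(0)|=O(z4^{-d})&&(d\leq L),\\
g_{a,d}(z)&=O(4^{-d})&&(d\geq L/2).
\end{align*}
In particular $\bar g=\sum_ag_a(z)$ is finite. The constant map shows that $\bar g\geq1$. Summing \eqref{eq:linear} over the degrees up to $L$, we get
\[
\sum_{d\leq L}h_d=\sum_a\sum_{d\leq L}Q_{a,d}(z)\sum_{d'\leq L-d}g_{a,d'}
=\sum_aQ_a(0)g_a+O(z\bar g)=O(z\bar g).
\]
On the other hand, Lemmas \ref{lem:enum} and \ref{lem:lower} give $g_{a,d}\leq O\big((d+1)^kz^k\big)\,T^{-e}h_{d+e}$, where $k\geq0$ depends only on $a$. For $d\leq L$ this is $O(h_{d+e})$. Summing over $a$ and over $d\leq L-e$ gives $\bar g=O(z\bar g)$. This is impossible for large $L$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:one} and \ref{thm:field}}\label{sec:final}

Now $C$ is arbitrary. The degeneration formula of \cite{Li}, extended to Deligne-Mumford stacks in \cite{AF}, applies when a smooth target degenerates to two smooth pieces meeting transversally. It expresses the invariants as sums of products of relative invariants of the pieces.

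For section classes it gives the usual gluing rules (cf.\ \cite{McDuff}). If the base degenerates to a tree of curves, and the fibration is smooth over the nodes, then $S$ is the quantum product of the elements of the components. Moreover
\begin{equation}\label{eq:glue}
\sum_{\beta\cdot F=1}T^{\omega\cdot\beta}\langle\iota_*\gamma_1,\dots,\iota_*\gamma_m\rangle^X_{g,\beta}=\int_FS(X,\omega)\star\gamma_1\star\dots\star\gamma_m.
\end{equation}
A trivial fibration over a curve of genus $h$ contributes $\mathbf{e}^{\star h}$. Here $\mathbf{e}$ is the quantum Euler class, defined by the condition that $\int_F\mathbf{e}\star a$ is the supertrace of $a\star{}$.

\begin{lem}\label{lem:genus}
For every rationally connected fibration and every K\"ahler class $\omega$, we have $S(X,\omega)\neq0$.
\end{lem}

\begin{proof}
Suppose $S(X,\omega)=0$. Since $H^{2,0}(X)=0$, the smallest rational subspace containing $\omega$ contains an integral ample class $H$. Curve classes of equal $\omega$-degree have equal $H$-degree, so $S(X,H)=0$.

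Choose a simply branched cover $\phi:C\to\PP^1$ from a general pencil of large degree. We can arrange that $\pi$ is smooth over the ramified fibers of $\phi$, and that each fiber of $\phi$ contains at most one critical value of $\pi$. Let $\cB$ be $\PP^1$ with orbifold points of order $2$ at the branch values $b_j$. The normalization $\tilde C$ of $C\times_{\PP^1}\cB$ is finite \'etale over $\cB$. Let $\cY\to\cB$ be the Weil restriction of $X\times_C\tilde C$. \'Etale locally it is a fiber product of fibrations, at most one of which is singular. So $\cY$ is a smooth proper orbifold, and it is smooth over the $b_j$.

Blow up the locus of non-trivial stabilizers, and let $Y$ be the coarse space. After the blow-up the stabilizers act by reflections, so $Y$ is smooth. The morphism $Y\to\PP^1$ is a rationally connected fibration. The norm $\operatorname{Nm}H$ is ample on the coarse space of $\cY$. Hence $H_Y=l\operatorname{Nm}H-E$ is ample for large $l$, where $E$ is the exceptional divisor. We show that $S(Y,H_Y)=0$, which contradicts Proposition \ref{prop:line}.

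Blow up $\cB\times\AAA^1$ at the points $(b_j,0)$, and pull $\cY$ back. Over the strict transforms of the $b_j\times\AAA^1$, perform the modification that defined $Y$. This degenerates $Y$ to $\cY$ with further components attached along the fibers $\cY_{b_j}$. The class $H_Y$ extends to the family and restricts to $l\operatorname{Nm}H$ on $\cY$. We place the insertion in a general fiber of $\cY$. By the degeneration formula, it suffices to prove that the section invariants of $\cY$ relative to the $\cY_{b_j}$ vanish, when summed over the classes of a given degree. There is one contact point over each $b_j$.

Such a relative stable map consists of a prestable relative map $\Gamma\to\cB$ of degree $1$ and a $C$-morphism $\Gamma\times_\cB\tilde C\to X$. Let $\mathfrak{P}$ be the stack of these maps $\Gamma\to\cB$, with degrees assigned to the components of $\Gamma\times_\cB\tilde C$ contracted in $C$, subject to stability. Let $\mathfrak{P}_0$ be the analogous stack of prestable maps of degree $1$ to $C$. These carry a marked point over each point of the $\phi^{-1}(b_j)$ and of the chosen general fiber of $\phi$.

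Stabilization gives a morphism $\mathfrak{P}\to\mathfrak{P}_0$. It is birational, because all nodes can be smoothed in both stacks. The space of relative stable maps to $\cY$ is the base change along this morphism of the space of stable maps to $X$. Both obstruction theories are given by the cohomology of the relative tangent complex of $\pi$. The morphism $\mathfrak{P}\to\mathfrak{P}_0$ is also proper. To see this, apply the same description to $C\times\PP^1$ in place of $X$. Both moduli spaces are then proper, and the maps of large degree on the horizontal component give a smooth cover of $\mathfrak{P}_0$.

Push-forward along a proper birational base change preserves virtual classes \cite{Costello,HW}. The evaluation maps for $\cY$ are products of evaluations in smooth fibers of $X$. So, up to a constant factor, the relative invariants are section invariants of $X$ with insertions from smooth fibers. Their sums vanish by \eqref{eq:glue}.
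\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:one}]
The first assertion follows from Lemma \ref{lem:genus}, and the second from Proposition \ref{prop:line}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:field}]
Let six points of $C$ approach $p=\pi(F)$ with distinct velocities. Take the double cover $C'\to C$ branched at these points, using the square root of the branch divisor which specializes to $\OO(3p)$. The curve $C'$ degenerates to two copies of $C$ joined by a curve of genus $2$ lying over $p$. The variety $X'=X\times_CC'$ is smooth, and the pull-back $\omega'$ of $\omega$ is K\"ahler. By the gluing rules and Lemma \ref{lem:genus},
\[
S(X,\omega)^{\star2}\star\mathbf{e}^{\star2}=S(X',\omega')\neq0.
\]

We conclude as in \cite{Abrams}. Nilpotent operators have supertrace zero, so $\mathbf{e}$ annihilates the nilradical of $QH(F,\omega)$. In a local factor which is not a field, $\mathbf{e}$ is therefore not a unit. It is then nilpotent, and so $\mathbf{e}^{\star2}=0$ in that factor. Hence $S(X,\omega)$ is non-zero in a factor which is a field.
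\end{proof}

\end{document}
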